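\documentclass[11pt, oneside]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1.2in]{geometry}
\usepackage[hidelinks]{hyperref}

\theoremstyle{plain}
\newtheorem{Theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{theorem}[lemma]{Theorem}
\numberwithin{equation}{section}

\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Ker}{Ker}
\newcommand{\R}{\mathbb R}
\newcommand{\bS}{\mathbb S}
\newcommand{\C}{\mathcal C}
\newcommand{\cL}{\mathcal L}
\newcommand{\cK}{\mathcal K}
\newcommand{\cX}{\mathcal X}
\newcommand{\pa}{\partial}
\newcommand{\Si}{\Sigma}
\newcommand{\p}{\mathfrak p}
\newcommand{\dd}{\mathfrak d}
\newcommand{\bg}{\mathbf g}
\newcommand{\bh}{\mathbf h}
\newcommand{\bk}{\mathbf k}
\newcommand{\gsc}{g_{\mathrm{sc}}}
\newcommand{\fsc}{f_{\mathrm{sc}}}
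\newcommand{\adm}{m_{\mathrm{ADM}}}

\begin{document}

\title[Static vacuum extensions and local well-posedness]{Static vacuum extensions near Schwarzschild hypersurfaces and a counterexample to local well-posedness}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that Bartnik's static extension problem is locally well-posed at every hypersurface enclosing the horizon or the singularity of a Schwarzschild manifold, in all dimensions and for all masses. We also disprove the conjecture of An and Huang that the problem is locally well-posed at every static vacuum manifold. In dimension three, both local existence and uniqueness fail for mean convex data arbitrarily close to those of the Schwarzschild horizon.
\end{abstract}
\maketitle

\section{Introduction}

Let $M$ be a manifold of dimension $n\ge3$ with compact boundary $\Si$ and one asymptotically flat end. A metric $g$ and a positive function $f$ on $M$ form a \emph{static vacuum pair} if
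\begin{equation}\label{eq:static}
f\Ric_g=\nabla_g^2f\quad\mbox{ and }\quad\Delta_gf=0\qquad\mbox{ in }M.
\end{equation}
We always assume $f\to1$ at infinity. Minimizers for Bartnik's quasi-local mass \cite{Ba89} are of this form \cite{Co,AJ}. Bartnik conjectured \cite[Conjecture 7]{Ba02} that the induced metric $\tau$ and mean curvature $\phi>0$ of the boundary of a compact $3$-manifold of nonnegative scalar curvature determine exactly one asymptotically flat static vacuum pair with
\begin{equation}\label{eq:bdry}
B(g):=(g^\intercal,H_g)=(\tau,\phi)\qquad\mbox{ on }\Si.
\end{equation}
We call $B(g)$ the \emph{Bartnik data}. The mean curvature is that of the unit normal $\nu$ pointing into $M$.

Bartnik's conjecture needs additional hypotheses \cite{An23}, and failure of global uniqueness is discussed in the preprint \cite{AK10}. An and Huang \cite[Conjecture 2]{AH24} proposed a local version. It asserts that near \emph{every} asymptotically flat static vacuum pair, the problem \eqref{eq:static}, \eqref{eq:bdry} has for all nearby data a solution that is geometrically unique and depends continuously on the data. For Euclidean exteriors, this was proved for the round sphere \cite{Mi,An15}, for star-shaped and generic boundaries \cite{AH22}, and recently for all connected boundaries \cite{AH26}. For a general background it holds at generic members of one-sided families of analytic hypersurfaces \cite{AH24}. Alexakis, An, Ellithy, and Huang \cite{AAEH} and Ellithy \cite{El} proved it at all spheres of symmetry in three-dimensional Schwarzschild manifolds.

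For $m\in\R$, put $r_*=(\max\{0,2m\})^{1/(n-2)}$. The Schwarzschild pair on $\{r>r_*\}\subset\R^n$ is
\[
\gsc=\fsc^{-2}dr^2+r^2\gamma_{\bS^{n-1}},\qquad \fsc=(1-2mr^{2-n})^{1/2}.
\]
A smooth, closed, connected, embedded hypersurface $\Si\subset\R^n$ is \emph{enclosing} if the bounded component $\Omega$ of its complement contains $\{r\le r_*\}$. Our first theorem removes from \cite[Theorem 1]{AAEH} the restrictions on the dimension and on the shape of the boundary.

\begin{Theorem}\label{th:existence}
Let $n\ge3$, $m\in\R$, $\alpha\in(0,1)$, and $q\in(\frac{n-2}2,n-2)$. Let $\Si$ be any enclosing hypersurface and $M=\R^n\setminus\Omega$. There are $\epsilon_0,C>0$ such that, if $\epsilon<\epsilon_0$ and $\|(\tau,\phi)-B(\gsc)\|_{\C^{2,\alpha}(\Si)\times\C^{1,\alpha}(\Si)}<\epsilon$, then \eqref{eq:static}, \eqref{eq:bdry} has a solution with $\|(g,f)-(\gsc,\fsc)\|_{\C^{2,\alpha}_{-q}(M)}<C\epsilon$. This solution is geometrically unique near $(\gsc,\fsc)$, and in a suitable gauge it is a smooth function of $(\tau,\phi)$.
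\end{Theorem}

The case $m=0$ is due to An and Huang \cite{AH26}. Connectedness of $\Si$ cannot be dropped, because a second component of $\Omega$ could be rotated about the origin without changing the data. Our second theorem shows that the background cannot be arbitrary either.

\begin{Theorem}\label{th:counter}
Let $n=3$, and let $\mathcal N$ be any $C^\infty$-neighborhood of the data $(4\gamma_{\bS^2},0)$ of the Schwarzschild horizon of mass one. There is a smooth asymptotically flat static vacuum pair $(g,f)$ on $\R^3\setminus B_1$, with $B(g)\in\mathcal N$ and $H_g>0$, that has both of the following properties in the $\C^{2,\alpha}_{-q}$ topology.
\begin{enumerate}
\item There are a neighborhood $\mathcal U$ of $(g,f)$ and a sequence of smooth data converging to $B(g)$ in $C^\infty$, none of which is realized by a static vacuum pair in $\mathcal U$.
\item Every neighborhood of $(g,f)$ contains two non-isometric smooth static vacuum pairs with the same Bartnik data, and these data lie in $\mathcal N$.
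\end{enumerate}
Moreover, all pairs close to $(g,f)$ are foliated by spheres of positive mean curvature, starting from the boundary.
\end{Theorem}

Thus \cite[Conjecture 2]{AH24} is false. Data near $(4\gamma_{\bS^2},0)$ are induced by small perturbations of a round hemisphere, and these have positive scalar curvature. Hence the uniqueness in Bartnik's conjecture also fails, even for boundaries of positive Gauss curvature and among extensions containing no closed minimal surface. The non-existence in Theorem~\ref{th:counter} is only local, and we do not treat counterexamples for $n\ge4$.

Both theorems rest on the linearization $L$ of $(g,f)\mapsto(f\Ric_g-\nabla_g^2f,\Delta_gf,B(g))$, acting on $(h,v)\in\C^{2,\alpha}_{-q}(M)$. We say that $\Ker L$ is \emph{trivial} if
\begin{equation}\label{eq:kernel}
\Ker L=\big\{(\cL_Xg,X(f)):X\in\cX(M)\big\},
\end{equation}
where $\cX(M)$ is the space of infinitesimal diffeomorphisms defined in Section~\ref{se:stable}. By \cite[Theorem 3]{AH24}, the conclusion of Theorem~\ref{th:existence} holds at any asymptotically flat static vacuum pair with smooth connected boundary that satisfies \eqref{eq:kernel}. So Theorem~\ref{th:existence} follows from the next statement.

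\begin{Theorem}\label{th:kernel}
For all $n\ge3$ and $m\in\R$, the operator $L$ at $(\gsc,\fsc)$ has trivial kernel on the exterior of every enclosing hypersurface.
\end{Theorem}

We prove Theorem~\ref{th:kernel} in Section~\ref{se:stable} by showing that the second variation of mass is positive. The principle that such positivity passes to exterior regions and eliminates the kernel is from \cite{AH26}. For $m>0$, the positivity is closely related to the mode stability of Schwarzschild spacetimes \cite{Mo,IK}. We give a direct proof, in a linearization of Bartnik's quasi-spherical gauge \cite{Ba93}, that covers $m<0$ as well.

In Section~\ref{se:fold} we show, under a boundary condition that holds near a horizon, that a nontrivial kernel destroys both existence and uniqueness nearby. The argument is modeled on the study of conjugate points by Morse and Littauer \cite{ML} and Warner \cite{Wa}. In Section~\ref{se:weyl} we find an explicit Weyl solution at which the second variation takes a negative value, and deduce that one of its exterior regions has a nontrivial kernel.

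\section{Second variation and the kernel at Schwarzschild}\label{se:stable}

Fix $\alpha\in(0,1)$ and $q\in(\frac{n-2}2,n-2)$. We use the weighted H\"older spaces of \cite[Section 2.1]{AH22}. A pair $(g,f)$ is \emph{asymptotically flat} if $(g-g_{\mathbb E},f-1)\in\C^{2,\alpha}_{-q}(M)$, and we consider only such pairs. Two pairs are \emph{equivalent} if they are related by a $\C^{3,\alpha}_{\mathrm{loc}}$ diffeomorphism that fixes $\Si$ pointwise and differs from a Euclidean motion by a term in $\C^{3,\alpha}_{1-q}$. Geometric uniqueness means uniqueness up to equivalence. The space $\cX(M)$ consists of the vector fields that vanish on $\Si$ and differ from a Euclidean Killing field by a term in $\C^{3,\alpha}_{1-q}$. Elements of the right side of \eqref{eq:kernel} are called \emph{trivial}. A prime on a geometric quantity denotes its linearization, and $A$ denotes the second fundamental form.

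Let $(g,f)$ be static vacuum. Then $R_g=0$, and $g$ is critical for $\hat g\mapsto\int fR_{\hat g}\,dV_{\hat g}$ under variations $h$ compactly supported in the interior. We set
\[
Q(h)=-\frac12\frac{d^2}{dt^2}\Big|_{t=0}\int fR_{g+th}\,dV_{g+th}=-\frac12\int\langle Ph,h\rangle\,dV,
\]
where $P$ is a formally self-adjoint operator of second order. By criticality, any path of metrics with initial velocity $h$ may be used to compute $Q(h)$. With $R'^*v=\nabla^2v-(\Delta v)g-v\Ric$, the linearized static vacuum equations are
\begin{equation}\label{eq:lin}
Ph+R'^*v=0,\qquad R'(h)=0.
\end{equation}
They are solved by $(\cL_Xg,X(f))$, so for compactly supported $X$,
\begin{equation}\label{eq:gauge}
Q(h+\cL_Xg)=Q(h)+\int X(f)R'(h)\,dV.
\end{equation}

\begin{lemma}\label{le:potential}
If $R'^*v=0$ and $v\in\C^1_{-q}(M)$, then $v=0$.
\end{lemma}
\begin{proof}
We have $\nabla^2v=v\Ric$. Integrating twice along rays from infinity gives $\sup_{r\ge R}r^q|v|\le CR^{-q}\sup_{r\ge R}r^q|v|$, so $v=0$ near infinity. Along any curve, $(v,dv)$ solves a linear homogeneous ODE. Hence $v=0$.
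\end{proof}

For the rest of this section, $(g,f)=(\gsc,\fsc)$. Fix $r_1>r_*$. Let $\mathcal H$ be the completion of the smooth symmetric tensors compactly supported in $\{r>r_1\}$ in the norm $\|\nabla h\|_{L^2}+\|r^{-1}h\|_{L^2}$. Its elements are extended by zero to $\{r>r_*\}$. After one integration by parts, $Q$ extends continuously to $\mathcal H$.

\begin{theorem}\label{th:positive}
Suppose $h\in\mathcal H$ satisfies $R'(h)=0$ in the sense of distributions on $\{r>r_*\}$. Then $Q(h)\ge0$. If $Q(h)=0$, then $h=\cL_Xg$ for some $X\in H^1_{\mathrm{loc}}$ that vanishes for $r\le r_1$.
\end{theorem}

We first deduce Theorem~\ref{th:kernel}.

\begin{proof}[Proof of Theorem~\ref{th:kernel}]
Choose $r_1$ with $\{r\le r_1\}\subset\Omega$, and let $(h,v)\in\Ker L$. Since $h^\intercal=0$, we can add a trivial element, with prescribed $\nabla_\nu X$ on $\Si$, so that all components of $h$ vanish on $\Si$. Extended by zero, $h$ is locally Lipschitz, and it lies in $\mathcal H$ because $2q>n-2$. As $h=0$ on $\Si$, integration by parts gives
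\[
\int_M\big(uR'(h)-\langle R'^*u,h\rangle\big)\,dV=2\int_\Si uH'(h)\,d\sigma=0\qquad\mbox{ for }u\in\C^2_{-q}(M).
\]
Hence $R'(h)=0$ in distributions across $\Si$. Taking $u=v$ and using \eqref{eq:lin}, we get $2Q(h)=\int_M\langle R'^*v,h\rangle\,dV=0$. By Theorem~\ref{th:positive}, $h=\cL_Xg$ with $X=0$ for $r\le r_1$.

The identity $\nabla^2X=\nabla h*1+\mathrm{Rm}*X$ shows that $X$ is locally $C^{1,1}$, and that it is $\C^{3,\alpha}_{\mathrm{loc}}$ on $M$. On the connected set $\Omega\cap\{r>r_*\}$, $X$ is a Killing field that vanishes on an open set. So $X=0$ there and on $\Si$. The same identity gives $|\nabla^2X|\le Cr^{-q-1}+Cr^{-n}|X|$. Gronwall's inequality along rays yields $|X|+r|\nabla X|\le Cr$, and then $\pa^2X\in\C^{1,\alpha}_{-q-1}$. Thus $\pa X$ converges to a constant matrix, which is skew because $h\to0$. Since $q\ne1$, it follows that $X\in\cX(M)$. Finally $R'^*(v-X(f))=0$, so $v=X(f)$ by Lemma~\ref{le:potential}.
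\end{proof}

\subsection{Quasi-spherical gauge and structure equations}
Write $d=n-1$ and $x=f^2$, so that $r\,\pa_rx=(d-1)(1-x)$. In this subsection, norms and differential operators refer to the unit sphere $(\bS^d,\gamma_0)$.

The group $O(n)$ acts unitarily on $\mathcal H$, preserves $Q$, and commutes with $R'$. So $h$ is the sum of its isotypic components, $Q(h)$ is the sum of their values, and each component satisfies $R'=0$. Suppose for now that $h$ lies in one isotypic component. Its angular dependence is then confined to a finite-dimensional space of smooth sections.

On each sphere, decompose $h^\intercal=r^2(2\varphi\gamma_0+\cL_\xi\gamma_0+2k)$, where $k$ is transverse-traceless and $\xi$ is orthogonal to the conformal Killing fields. With $X=r\varphi\,\pa_r+\xi$ we obtain
\begin{equation}\label{eq:normal}
h-\cL_Xg=-2ax^{-1}dr^2+r^2(dr\otimes\omega+\omega\otimes dr)+2r^2k
\end{equation}
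for a function $a$ and a tangential field $\omega$. Put $p=-\frac rd\Div\omega$ and $w=a+p$, and let $\mathring{\mathcal D}\omega$ be the traceless part of $\frac12\cL_\omega\gamma_0$.

\begin{proposition}\label{pr:structure}
If $R'(h)=0$, then
\begin{align}
&2d\,xr\,\pa_rw+d\big((d+1)x+d-1\big)w+\big(d(d-1)-d(d+1)x\big)a-2\Delta a=0,\label{eq:con}\\
&\begin{aligned}Q(h)=\iint\Big[&|\nabla k|^2+2|k|^2+xr^2\big(|\pa_rk|^2+|\mathring{\mathcal D}\omega|^2\big)\\
&-d(d-1)\big(xw^2+(1-x)aw\big)\Big]r^{d-2}\,d\sigma\,dr.\end{aligned}\label{eq:Q}
\end{align}
\end{proposition}
\begin{proof}
First let $h$ be smooth and compactly supported, with no condition on $R'(h)$. The tensor \eqref{eq:normal} is the initial velocity of the metrics with lapse $\zeta=f^{-1}(1+ta)^{-1}$, shift $t\omega$, and induced metric $\gamma=r^2\gamma_0e^{2tk}$ on the spheres. The area form does not depend on $t$, and
\[
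H=\tfrac{d}{r}f\,(1+ta)(1+tp),\qquad |\mathring A|_\gamma^2=t^2x|\pa_rk-\mathring{\mathcal D}\omega|^2+O(t^3).
\]
The first variation of $R_\gamma$ vanishes. By \cite[Theorem 4.60]{Be}, the $t^2$-coefficient of $\int r^2R_\gamma\,d\sigma$ is $-\int(|\nabla k|^2+2|k|^2)\,d\sigma$. Now use
\[
R=R_\gamma-2\zeta^{-1}\Delta_\gamma\zeta-2\nu(H)-\tfrac{d+1}dH^2-|\mathring A|_\gamma^2 .
\]
Its linearization shows that the left side of \eqref{eq:con} equals $-r^2R'(h)$. Integrating by parts, we also find that, up to a constant,
\[
\int fR\,dV=\iint\Big[f\zeta\big(R_\gamma+\tfrac{d-1}dH^2-|\mathring A|_\gamma^2\big)+2(\pa_rf)H\Big]r^d\,d\sigma\,dr.
\]
In the $t^2$-coefficient of the bracket, the terms in $a$ and $p$ add up to $d(d-1)r^{-2}$ times
\[
a^2+x(2ap+p^2)+(1-x)ap=xw^2+(1-x)aw,
\]
and $\pa_rk$ is $L^2$-orthogonal to $\mathring{\mathcal D}\omega$. By \eqref{eq:gauge}, formula \eqref{eq:Q} holds with the extra term $\int X(f)R'(h)\,dV$ on the right.

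Within one isotypic component, the norm of $\mathcal H$ controls $a$, $r\omega$, $k$, and $r\pa_rk$ in $L^2(r^{d-2}dr\,d\sigma)$. Since $X(f)=r\varphi\,\pa_rf$, the extra term is also continuous on $\mathcal H$ after an integration by parts, and it vanishes if $R'(h)=0$. The proposition follows by density.
\end{proof}

\subsection{Positivity}
\begin{proof}[Proof of Theorem~\ref{th:positive}]
Write $\omega=\omega_0+\nabla b$ with $\Div\omega_0=0$. The two parts have orthogonal images under $\mathring{\mathcal D}$. The contribution of $k$ and $\omega_0$ to \eqref{eq:Q} is nonnegative. It vanishes only if $k=0$ and $\omega_0$ is Killing on each sphere. In that case $\omega_0$ is removed by the vector field $\int_{r_1}^r\omega_0\,dr$.

It remains to study the coefficients of $a$, $b$, $p$, $w$ with respect to a normalized spherical harmonic $Y$ with $\Delta Y=-\lambda Y$. We denote them by the same letters. Set
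\[
\kappa=\frac{d-1}{d+1},\qquad D=\kappa+\frac{2\lambda}{d(d+1)}.
\]
Then \eqref{eq:con} reads
\begin{equation}\label{eq:ode}
\tfrac2{d+1}\,xr\,\pa_rw+(x+\kappa)w+(D-x)a=0.
\end{equation}
In particular, $w$ is locally $H^1$ and $w(r_1)=0$. If $\lambda=0$, then $w=a$, and \eqref{eq:ode} gives $a=0$.

Let $\lambda\ge d$ and $e=1-d/\lambda$. By Bochner's formula, the term $r^2|\mathring{\mathcal D}\nabla(bY)|^2$ integrates over the sphere to $d(d-1)ep^2$. So this mode contributes $d(d-1)Q_\lambda$ to \eqref{eq:Q}, where
\[
Q_\lambda=\int_{r_1}^\infty\big[ex(w-a)^2-xw^2-(1-x)aw\big]r^{d-2}\,dr.
\]
Let $\mu$ be a bounded Lipschitz function of $x$, and denote $d/dx$ by a dot. Multiply \eqref{eq:ode} by $\mu wr^{d-2}$ and integrate. The boundary term at infinity vanishes along a sequence, since $\int w^2r^{d-2}dr<\infty$. Using $\pa_r(xr^{d-1})=(d-1)r^{d-2}$, we get
\begin{equation}\label{eq:mult}
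\int_{r_1}^\infty\Big[\mu(D-x)aw+x\big(\mu-\kappa(1-x)\dot\mu\big)w^2\Big]r^{d-2}\,dr=0.
\end{equation}
Adding \eqref{eq:mult} with $\mu=1$, and noting that $D-1=e(D-\kappa)$, gives
\begin{equation}\label{eq:Ql}
Q_\lambda=e\int_{r_1}^\infty\big[x(w-a)^2+(D-\kappa)aw\big]r^{d-2}\,dr.
\end{equation}

If $\lambda=d$, then $Q_\lambda=0$. Let $\chi$ solve $\pa_r\chi+\chi/(rx)=b$ with $\chi=0$ for $r\le r_1$. Subtracting the Lie derivative of $g$ along $\chi(rY\pa_r+\nabla Y)$ preserves the form \eqref{eq:normal} and removes $b$. Then $w=a$, and \eqref{eq:ode} gives $a=0$.

If $\lambda>d$, then $e>0$ and $D>1$. Define
\[
(s,\sigma)=\begin{cases}\Big(\dfrac\kappa D,\ \dfrac{\kappa+(1-2\kappa/D)x}{D-x}\Big)&\mbox{ for }0<x\le D/2,\\[3mm]
\Big(1-\dfrac{D-\kappa}{2x},\ 1\Big)&\mbox{ for }x\ge D/2.\end{cases}
\]
The function $\sigma$ is bounded and Lipschitz, $0<s<1$, and $\sigma(D-x)=x+\kappa-2sx$. Adding \eqref{eq:mult} with $\mu=\sigma-1$ to the integral in \eqref{eq:Ql} gives
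\[
Q_\lambda=e\int_{r_1}^\infty x\big[(a-sw)^2+Vw^2\big]r^{d-2}\,dr,\qquad V=\sigma-\kappa(1-x)\dot\sigma-s^2.
\]
For $x>D/2$ we have $V=1-s^2>0$. For $x<D/2$ we have $\sigma=2s-1+\frac{D-\kappa}{D-x}$, and hence
\[
V=\frac{(1-s)\,x}{(D-x)^2}\big[(1-s)(D-x)+\kappa(D-1)\big]>0.
\]
So $Q_\lambda\ge0$, with equality only if $a=w=b=0$.

Summing over the isotypic components gives $Q(h)\ge0$. If equality holds, each component is $\cL_Xg$ for some $X\in H^1_{\mathrm{loc}}$ vanishing for $r\le r_1$. For such fields, Korn's inequality bounds $\|X\|_{H^1}$ by $C_R\|\cL_Xg\|_{L^2}$ on $\{r_1<r<R\}$. So their sum converges in $H^1_{\mathrm{loc}}$, which completes the proof.
\end{proof}

\section{Failure of well-posedness near a nontrivial kernel}\label{se:fold}

From now on $n=3$ and $M$ is diffeomorphic to $\R^3\setminus B_1$. We write $\p=(g,f)$ for pairs and $\dd=(\gamma,H)$ for data. This section is devoted to the following result.

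\begin{theorem}\label{th:fold}
Let $\bar\p=(\bar g,\bar f)$ be a static vacuum pair with $(\bar g-g_{\mathbb E},\bar f-1)\in\C^\infty_{-q}(M)$ and nontrivial kernel. Suppose that, on $\Si$,
\begin{equation}\label{eq:hyp}
H>0,\qquad \bar fA-\nu(\bar f)\gamma\ \mbox{ is negative definite},
\end{equation}
and that $H$ has a nondegenerate saddle point. Let $\mathcal N$ be a $C^\infty$-neighborhood of $B(\bar g)$. Then every neighborhood of $\bar\p$ contains a smooth static vacuum pair, with data in $\mathcal N$, that has properties {\rm(1)} and {\rm(2)} of Theorem~\ref{th:counter}.
\end{theorem}

\subsection{Boundary identities}
To a pair $\p$ we associate the metric $\bg=g+f^2dx_0^2$ on $S^1\times M$, which is Ricci flat exactly when $\p$ is static vacuum. Deformations $(h,v)$ are identified with $\bh=h+2fv\,dx_0^2$. Bulk integrals are taken over $M$ with respect to $f\,dV_g$. We also define a linear functional on variations of the data by
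\[
\Theta_\p(\dot\gamma,\dot H)=\int_\Si\Big(\langle fA-\nu(f)\gamma,\dot\gamma\rangle+2f\dot H\Big)\,d\sigma .
\]
Equivalent pairs have the same $\Theta$. The Regge--Teitelboim functional $-16\pi\adm+\int R_gf\,dV_g$ is defined on all asymptotically flat pairs. Its first variation is $-\int\langle G_\bg,\bh\rangle+\Theta_\p(B'\bh)$, where $G$ is the Einstein tensor; see \cite[Section 2.2]{AH24} and \cite{AK13}. Hence, along any $C^1$ family of static vacuum pairs,
\begin{equation}\label{eq:first}
-16\pi\,d\adm=\Theta_\p(dB).
\end{equation}
The symmetry of the second variation at a static vacuum pair gives the Green identity
\begin{equation}\label{eq:green}
\int\langle G'(\bh),\bk\rangle+\Theta'(\bk)(B'\bh)=0\qquad\mbox{ for }\bk\in\Ker L\mbox{ and }\bh\in\C^{2,\alpha}_{-q}.
\end{equation}
For $\bk\in\Ker L$, the condition $\Theta'(\bk)=0$ says that $v$, $A'$, and $(\nu f)'$ vanish on $\Si$. Since $M$ is simply connected, \cite[Theorem 5]{AH24} states that such an element is trivial. Thus
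\begin{equation}\label{eq:cauchy}
\bk\in\Ker L\mbox{ is trivial if and only if }\Theta'(\bk)=0.
\end{equation}

For a static vacuum pair, put $w=\nu(f)$. The Gauss and Codazzi equations on $\Si$ read
\begin{equation}\label{eq:GC}
2(\Delta_\gamma f+Hw)=f(R_\gamma-H^2+|A|^2),\qquad dw-A(\nabla f)=f(\Div_\gamma A-dH).
\end{equation}
The next lemma is the identity behind Bartnik's evolution formula for his mass; compare \cite{LM}.

\begin{lemma}\label{le:bartnik}
Let $\p$ be static vacuum with data $(\gamma,H)$. Let $\tilde A$ be a symmetric tensor on $\Si$ with trace $H$, let $\zeta,\tilde R$ be functions, and let $Y$ be a tangential vector field. Put
\[
\dot\gamma=2\zeta\tilde A+\cL_Y\gamma,\qquad \dot H=-\Delta_\gamma\zeta-\tfrac12\zeta\big(\tilde R-R_\gamma+H^2+|\tilde A|^2\big)+Y(H).
\]
Then $-\Theta_\p(\dot\gamma,\dot H)=\int_\Si\zeta f\big(|A-\tilde A|^2+\tilde R\big)\,d\sigma$.
\end{lemma}
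\begin{proof}
Integrate by parts. The terms in $Y$ cancel by the second equation of \eqref{eq:GC}. The remaining integrand of $\Theta_\p$ is $\zeta$ times
\[
2f\langle A,\tilde A\rangle-2(\Delta_\gamma f+Hw)-f(\tilde R-R_\gamma+H^2+|\tilde A|^2),
\]
and we apply the first equation of \eqref{eq:GC}.
\end{proof}

Note that $(\dot\gamma,\dot H)$ is the variation of the data of a surface with second fundamental form $\tilde A$ that moves with velocity $\zeta\nu+Y$ in a manifold of scalar curvature $\tilde R$.

\begin{lemma}\label{le:strict}
Assume \eqref{eq:hyp}. If $\bk=(h,v)\in\Ker L$ and $A'(h)=0$ on $\Si$, then $\bk$ is trivial.
\end{lemma}
\begin{proof}
We drop the bars. Equations \eqref{eq:GC} are linear in $(f,w)$, and their coefficients do not vary to first order. So $(v,w')$ solves them as well. Writing $v=\varphi f$ and $w'=\varphi w+\omega$, we obtain
\[
\Div_\gamma(f^2\nabla\varphi)=-fH\omega,\qquad d\omega=(fA-w\gamma)(\nabla\varphi).
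\]
Therefore $\int_\Si fH\omega^2=\int_\Si f^2(fA-w\gamma)(\nabla\varphi,\nabla\varphi)$. By \eqref{eq:hyp}, $\omega=0$ and $\varphi$ is constant, so $\Theta'(\bk)=\varphi\,\Theta_\p$.

Let $Z$ be a vector field that vanishes near $\Si$ and equals $x^i\pa_i$ near infinity. The scaling deformation $\bh=(2g-\cL_Zg,-Z(f))$ has $G'(\bh)=0$ and $B'\bh=(2\gamma,-H)$. So \eqref{eq:green} gives $\varphi\int_\Si w\,d\sigma=0$. The trace of \eqref{eq:hyp} shows $w>0$. Hence $\varphi=0$, and \eqref{eq:cauchy} applies.
\end{proof}

\subsection{Reduction to finite dimensions}
Let $\beta=-\Div+\frac12d\tr$ be the Bianchi operator of $\bar\bg$, let $\delta_\bg^*W=\frac12\cL_W\bg$, and set
\[
\Phi(\p)=\big(\Ric_\bg+\delta^*_\bg\beta\bg,\ \beta\bg|_\Si\big)\in\C^{0,\alpha}_{-q-2}(M)\times\C^{1,\alpha}(\Si).
\]
The condition $\beta\bg=0$ is the static-harmonic gauge. We use two facts from \cite[Section 3]{AH24}; see also \cite{AK13}.
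\begin{itemize}
\item[(a)] The linearization $(\Phi',B')$ at $\bar\p$, defined on $\C^{2,\alpha}_{-q}(M)$, is an elliptic boundary value problem and is Fredholm of index zero. Its kernel $\cK$ consists of the elements of $\Ker L$ with $\beta\bk=0$, and it represents all of $\Ker L$ modulo trivial elements. The trivial elements of $\cK$ form a six-dimensional space $\cK_0$.
\item[(b)] There is a closed complement $\mathcal S$ of $\cK_0$ (the orthogonal gauge) such that every pair sufficiently close to $\bar\p$ is equivalent to a pair in $\bar\p+\mathcal S$, as close to $\bar\p$ as we wish, with $\beta\bg=0$.
\end{itemize}
Let $\bk_1,\dots,\bk_k$ be a basis of $\cK\cap\mathcal S$, and let $\bar\dd=B(\bar g)$. By \eqref{eq:cauchy}, there are smooth variations $e_1,\dots,e_k$ of the data with $\Theta'(\bk_i)(e_j)=\delta_{ij}$. Let $e_0$ be any further smooth variation.

\begin{proposition}\label{pr:reduction}
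There are a smooth family $\p(t,y)$ of smooth static vacuum pairs and a smooth function $F(t,y)$, defined near $0\in\R^k\times\R$, with the following properties. Write $b=\nabla_tF$. Then $\p(0)=\bar\p$, $\pa_{t_i}\p(0)=\bk_i$, $b(0)=0$, $\nabla_tb(0)=0$, and
\begin{gather}
B(\p)=\bar\dd+ye_0+\textstyle\sum b_ie_i,\qquad (\Theta_\p-\Theta_{\bar\p})(e_i)=t_i\quad(1\le i\le k),\label{eq:system}\\
F=16\pi\adm(\p)+\textstyle\sum b_i\Theta_\p(e_i),\qquad \pa_yF=-\Theta_\p(e_0).\label{eq:F}
\end{gather}
Conversely, a static vacuum pair close to $\bar\p$ that satisfies \eqref{eq:system} for some small $(t,y,b)$ is equivalent to $\p(t,y)$, and $b=\nabla_tF(t,y)$.
\end{proposition}
\begin{proof}
If $\Phi(\p)=0$, then by the Bianchi identity $W=\beta\bg$ is a weak solution of $\nabla^*\nabla W=\Ric_\bg(W)$ with $W|_\Si=0$. For $\p$ near $\bar\p$, $r^2|\Ric_\bg|$ is uniformly small. Testing with $W$ and using Hardy's inequality gives $W=0$, so $\p$ is static vacuum.

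For a deformation $\bk$ of $\p$, put $\hat\bk=\bk-\frac12(\tr\bk)\bg$ and define a functional on the target of $\Phi$ by
\[
\ell_{\p,\bk}(E,W_0)=\int\langle E,\hat\bk\rangle+\int_\Si\hat\bk(W_0,\nu)f\,d\sigma.
\]
If $\Div_\bg\hat\bk=0$, integration by parts gives $\ell_{\p,\bk}(\delta_\bg^*W,W|_\Si)=0$ for all $W\in\C^{1,\alpha}_{-q-1}$. So \eqref{eq:green} shows that, for $\bk\in\cK$, the functional $(\ell_{\bar\p,\bk},\Theta'(\bk))$ annihilates the range of $(\Phi',B')$. These functionals form a space of dimension $\dim\cK$, so by (a) they define the range. By \eqref{eq:cauchy}, the range of $\Phi'$ is then the common kernel of the $\ell_{\bar\p,\bk}$ with $\bk\in\cK_0$. Let $\pi$ be a bounded projection onto this range.

We claim that $\pi\Phi(\p)=0$ implies $\Phi(\p)=0$ for $\p$ near $\bar\p$. Consider the operator $X\mapsto2\beta_\bg\delta^*_\bg X\in\C^{0,\alpha}_{-q-1}$, acting on fields that vanish on $\Si$ and differ from a Euclidean Killing field by a term in $\C^{2,\alpha}_{1-q}$. At $\bar\p$ it equals $\nabla^*\nabla$. Its Dirichlet problem is injective on decaying fields by the maximum principle, so by duality it is surjective at the present weight. Its kernel therefore has a basis $X_1,\dots,X_6$ that varies continuously with $\p$, and at $\bar\p$ the tensors $\delta^*X_i$ span $\cK_0$. Diffeomorphism invariance of the Regge--Teitelboim functional gives $\int\langle G_\bg,\delta_\bg^*X_i\rangle=0$ \cite[Section 2.2]{AH24}. Hence $\ell_{\p,\delta^*X_i}(\Phi(\p))=0$ for all $i$. These six functionals separate the points of $\Ker\pi$ at $\bar\p$, and so also nearby. This proves the claim.

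Now solve $\pi\Phi(\p)=0$ together with \eqref{eq:system} for $(\p,b)\in(\bar\p+\mathcal S)\times\R^k$. The linearized system is an isomorphism. Indeed, the solvability conditions given by $\bk_1,\dots,\bk_k$ determine the variation of $b$, and the last $k$ equations remove the freedom of adding a combination of the $\bk_i$. The implicit function theorem gives $\p(t,y)$ and $b(t,y)$, with $\pa_{t_i}(\p,b)(0)=(\bk_i,0)$. These pairs are static vacuum, and they are smooth by elliptic regularity. The converse statement follows from (b) and the uniqueness in the implicit function theorem. Finally, define $F$ by \eqref{eq:F}. Then \eqref{eq:first} gives $dF=\sum b_i\,dt_i-\Theta_\p(e_0)\,dy$.
\end{proof}

\subsection{The singular set}
The following lemma adapts Warner's analysis of the conjugate locus \cite{Wa}.

\begin{lemma}\label{le:warner}
Let $F(t,y)$ be smooth near $0\in\R^k\times\R$ with $k\ge1$, and put $b=\nabla_tF$ and $S=\nabla_t^2F$. Suppose $S(0)=0$ and $\pa_YS(0)$ is positive definite for some vector $Y$. Then there are points $(t_*,y_*)$ arbitrarily close to $0$ such that $b(\cdot,y_*)$ maps some neighborhood of $t_*$ onto a set that is not a neighborhood of $b(t_*,y_*)$, and one of the following holds for $y=y_*$.
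\begin{enumerate}
\item[(i)] Every neighborhood of $t_*$ contains two points with the same value of $b$ and different values of $F-b\cdot t$.
\item[(ii)] The map $b$ is constant on a submanifold of positive dimension through $t_*$.
\end{enumerate}
\end{lemma}
\begin{proof}
Work in a small neighborhood of $0$ where $\pa_YS>0$. The least eigenvalue of $S$ increases strictly in the direction $Y$, so its zero set $\Gamma$ is a continuous graph in that direction. Choose $z\in\Gamma$ at which $j=\dim\Ker S\ge1$ is least. By semicontinuity, $\dim\Ker S=j$ on $\Gamma$ near $z$.

Split $t=(t',t'')$ orthogonally, with $t'$ ranging over $\Ker S(z)$, and split $b=(b',b'')$ in the same way. Then $t'$ and $\omega=(b'',y)$ are coordinates near $z$. In these coordinates, $\tilde S=\pa b'/\pa t'$ is the Schur complement of the $t''$-block of $S$. It vanishes on $\Gamma$. Also $\pa_Y\tilde S(z)>0$, because the off-diagonal blocks of $S$ vanish at $z$. Put $\varphi=\tilde S_{11}$. Near $z$, the set $\{\varphi=0\}$ is a smooth graph in the direction $Y$ that contains $\Gamma$, so it equals $\Gamma$. Hence $\tilde S=\varphi N$, with $N$ smooth and positive definite.

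Suppose first that $\pa_{t'}\varphi\ne0$ at some point of $\Gamma$ near $z$, and take this point as $(t_*,y_*)$. There, $\pa_l\tilde S_{ai}=\pa_i\tilde S_{al}$ gives $(\pa_l\varphi)N_{ai}=(\pa_i\varphi)N_{al}$, which forces $j=1$. So for fixed $\omega$, the function $b'$ of $t'$ has a nondegenerate extremum, and $b$ omits values arbitrarily close to $b(t_*,y_*)$. Take $t'_-<t'_+$ on either side of the extremum with the same value $b'_0$ of $b'$. For fixed $\omega$ we have $d(F-b\cdot t)=-t'db'$. So the two values of $F-b\cdot t$ differ by $\int_{t'_-}^{t'_+}(b'-b'_0)\,dt'\ne0$. This is (i).

Otherwise, the $t'$-directions are tangent to $\Gamma$. Then $\Gamma$ contains the set $\{\omega=\omega(z)\}$ near $z$, and $b'$ is constant on this set. This gives (ii) at $z$. It also shows that, near $z$ and for $y=y(z)$, the values with $b''=b''(z)$ and $b'\ne b'(z)$ are omitted.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:fold}]
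Let $\bar A$ be the second fundamental form of $\Si$ in $\bar g$. For smooth data $\dd=(\gamma,H)$, define
\[
\tilde A(\dd)=\bar A+\tfrac12(H-\tr_\gamma\bar A)\gamma,\qquad V(\dd)=\Big(2\tilde A,\ \tfrac12\big(R_\gamma-H^2-|\tilde A|^2\big)\Big).
\]
Apply Proposition~\ref{pr:reduction} with $e_0=V(\bar\dd)$. For $y=0$, the data $\dd$ of $\p=\p(t,0)$ equal $\bar\dd+\sum b_ie_i$ with $b=O(|t|^2)$. By \eqref{eq:F} and Lemma~\ref{le:bartnik} with $\zeta=1$ and $\tilde R=0$,
\begin{align*}
\pa_yF(t,0)&=\int_\Si f\,|A-\tilde A(\dd)|^2\,d\sigma+\Theta_\p\big(V(\dd)-V(\bar\dd)\big)\\
&=\int_\Si\bar f\,\Big|\sum t_iA'(\bk_i)\Big|^2d\sigma+c\cdot\nabla_tF(t,0)+O(|t|^3)
\end{align*}
for a constant vector $c\in\R^k$. With $Y=\pa_y-c\cdot\pa_t$, this gives
\[
\pa_Y\pa_{t_i}\pa_{t_j}F(0)=2\int_\Si\bar f\,\langle A'(\bk_i),A'(\bk_j)\rangle\,d\sigma .
\]
This matrix is positive definite by Lemma~\ref{le:strict}. Take $(t_*,y_*)$ from Lemma~\ref{le:warner}, very close to $0$, and let $\p_*=\p(t_*,y_*)$. All data in \eqref{eq:system} are close to $\bar\dd$ in $C^\infty$.

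Let $O$ be the neighborhood of $t_*$ given by the lemma. Let $\mathcal U$ be a neighborhood of $\p_*$ on which the converse in Proposition~\ref{pr:reduction} applies and the vector $\big((\Theta_\p-\Theta_{\bar\p})(e_i)\big)_i$ lies in $O$. If $b$ is close to $b(t_*,y_*)$ and not in $b(O,y_*)$, then no static vacuum pair in $\mathcal U$ has data $\bar\dd+y_*e_0+\sum b_ie_i$. This proves (1).

In case (i), by \eqref{eq:system} and \eqref{eq:F}, we obtain pairs near $\p_*$ with the same data and different ADM masses. They are not isometric.

In case (ii), every neighborhood of $\p_*$ contains infinitely many pairs with the same data $(\gamma,H)$ and pairwise different $\Theta$. The function $H$ still has a nondegenerate saddle. A Killing field of $\gamma$ preserving $H$ must vanish there and generate rotations that preserve an indefinite Hessian, so it is zero. Hence the symmetry group of $(\gamma,H)$ is finite. An isometry between two of our metrics matches the static potentials, by Lemma~\ref{le:potential}. It therefore restricts to a symmetry of the data that carries one $\Theta$ to the other. So each isometry class contains only finitely many of these pairs, and (2) follows.
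\end{proof}

\section{An unstable Weyl solution}\label{se:weyl}

It remains to find a pair to which Theorem~\ref{th:fold} applies. It will be an exterior region of the following one.

\begin{proposition}\label{pr:unstable}
Let $\mathcal N$ be as in Theorem~\ref{th:counter}. There are a static vacuum pair $(g,f)$ with $(g-g_{\mathbb E},f-1)\in\C^\infty_{-q}$, a foliation of its domain by spheres $\Si_s$, $s\ge s_0$, and a number $s_1>s_0$ with the following properties.
\begin{enumerate}
\item Each $\Si_s$ has positive mean curvature, for $g$ and for all metrics near $g$ in $\C^{2,\alpha}_{-q}$.
\item For $s\in[s_0,s_1]$, the data of $\Si_s$ lie in $\mathcal N$, condition \eqref{eq:hyp} holds, and $H$ has a nondegenerate saddle.
\item There is a smooth tensor $h$, compactly supported between $\Si_{s_0}$ and $\Si_{s_1}$, with $R'(h)=0$ and $Q(h)<0$.
\end{enumerate}
\end{proposition}

Granting this, we prove Theorem~\ref{th:counter}. The argument is the analogue of Jacobi's criterion, with Lemma~\ref{le:bartnik} supplying the Weierstrass excess function.

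\begin{proof}[Proof of Theorem~\ref{th:counter}]
We may take $\mathcal N$ open. By Theorem~\ref{th:fold}, it suffices to show that the exterior of some $\Si_s$, $s\in[s_0,s_1]$, has a nontrivial kernel. Suppose not. Identify these exteriors with a fixed $M$ by diffeomorphisms that depend smoothly on $s$ and are the identity near infinity. We obtain a path of pairs $\p_s$ with data $\dd(s)$. By \cite[Theorem 3]{AH24}, each $\p_s$ has a smooth local solution map $\dd\mapsto\p^s(\dd)$, and nearby solutions are unique up to equivalence.

By compactness, we can divide $[s_0,s_1]$ into finitely many closed intervals, each with a point $c$ such that $\p^c(\dd(s))$ is equivalent to $\p_s$ throughout the interval. At a common endpoint $s$, local uniqueness at $\p_s$ shows that the two solution maps give equivalent pairs for all data near $\dd(s)$.

Let $\dd_t(s)$ be the data of $\Si_s$ in the metric $g_t=g+th$. For small $t$, let $m_t(s)$ be the mass of $\p^c(\dd_t(s))$, and let $f_{t,s}$ be the boundary value of its potential. Then $m_t$ is continuous and piecewise smooth in $s$, and $f_{t,s}=f|_{\Si_s}+O(t)$. Since $h$ vanishes near $\Si_{s_0}$ and $\Si_{s_1}$, we have $m_t(s_0)=m_t(s_1)=\adm(g)$. Apply \eqref{eq:first} and Lemma~\ref{le:bartnik}, where $\zeta>0$, $\tilde A$, and $\tilde R$ are the lapse, second fundamental form, and scalar curvature for $g_t$. We find
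\[
0=16\pi\big(m_t(s_1)-m_t(s_0)\big)\ge\int_{s_0}^{s_1}\!\!\int_{\Si_s}f_{t,s}R_{g_t}\,\zeta\,d\sigma\,ds=-t^2Q(h)+O(t^3),
\]
where the last step uses $R_{g_t}=O(t^2)$. This contradicts $Q(h)<0$.
\end{proof}

\subsection{The metrics}
Let $x=\cosh\xi$ and $y=\cos\theta$, with $\xi>0$ and $0\le\theta\le\pi$, and put $\rho=\sinh\xi\sin\theta$ and $z=xy$. Weyl's pair
\[
g=e^{-2U}\big(e^{2k}(d\rho^2+dz^2)+\rho^2d\varphi^2\big),\qquad f=e^U
\]
is static vacuum if $U$ is an axisymmetric Euclidean harmonic function and $k_\rho=\rho(U_\rho^2-U_z^2)$, $k_z=2\rho U_\rho U_z$ \cite{We}. For decaying $U$, we obtain $k$ by integrating from infinity the equation
\[
k_x=\frac{1-y^2}{x}\Big[\frac{x^2-1}{x^2-y^2}(xU_x-yU_y)^2-U_y^2\Big].
\]
Recall the Legendre functions $Q_0=\frac12\log\frac{x+1}{x-1}$, $Q_1=xQ_0-1$, and $Q_2=\frac12(3x^2-1)Q_0-\frac32x$, which satisfy $0<Q_2<Q_1<Q_0$ for $x>1$. We take
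\[
U=-Q_0+\delta W,\qquad W=\tfrac23Q_0-\tfrac13(3y^2-1)Q_2 .
\]
For $\delta=0$ this is the Schwarzschild pair of mass one. The perturbation is the Erez--Rosen quadrupole \cite{ER} plus a monopole, chosen so that the logarithmic singularity cancels at the poles. One computes
\[
W_x=-\frac{1-y^2}{x^2-1}-(3y^2-1)Q_1,\qquad W_y=-2yQ_2,\qquad xW_x-yW_y=(x^2-y^2)Q_1',
\]
where $Q_1'=Q_0-x/(x^2-1)$. It follows that $k=\frac12\log\frac{x^2-1}{x^2-y^2}+\kappa$, with
\[
\kappa=(1-y^2)\Big(2\delta Q_1(x)-\delta^2\int_x^\infty\big[(u^2-1)(u^2-y^2)Q_1'(u)^2-4y^2Q_2(u)^2\big]\frac{du}u\Big).
\]
Therefore
\begin{equation}\label{eq:weyl}
g=(x+1)^2e^{-2\delta W}\big[e^{2\kappa}(d\xi^2+d\theta^2)+\sin^2\theta\,d\varphi^2\big],\qquad f=e^{\delta W}\tanh\tfrac\xi2 .
\end{equation}
Since $\kappa$ is $1-y^2$ times a polynomial in $y$, the pair is smooth on $(0,\infty)\times\bS^2$. With $x$ as the radial coordinate, it differs from the Euclidean pair near infinity by a term in $\C^\infty_{-1}$. We write it as
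\[
g=e^{2\Gamma-2\psi}(d\xi^2+d\theta^2)+e^{2\psi}d\varphi^2,\quad e^\psi=(x+1)e^{-\delta W}\sin\theta,\quad e^\Gamma=(x+1)^2e^{\kappa-2\delta W}\sin\theta,
\]
and note that $\rho=fe^\psi$. The spheres of constant $\xi$ have mean curvature $H=e^{\psi-\Gamma}\sinh\xi\,\Gamma_x$, where
\begin{equation}\label{eq:Gx}
\begin{split}
\Gamma_x=\frac2{x+1}&+2\delta\Big[(1-y^2)\Big(Q_0-\frac1{x+1}\Big)+(3y^2-1)Q_1\Big]\\
&+\delta^2\,\frac{1-y^2}x\Big[(x^2-1)(x^2-y^2)(Q_1')^2-4y^2Q_2^2\Big].
\end{split}
\end{equation}

Fix $\Lambda>0$, and put $\delta=\Lambda\epsilon$, $\xi=\epsilon\tau$, and $\mu=\Lambda\sin^2\theta$. For $\tau$ in a compact subset of $(0,\infty)$, the quantities $\delta W$ and $\kappa$ are $O(\epsilon|\log\epsilon|)$, together with all derivatives in $\tau$ and $y$. As $\epsilon\to0$, we have, with all such derivatives,
\begin{equation}\label{eq:limits}
\psi_\xi\to\frac\mu\tau,\qquad \epsilon^{-1}\Gamma_\xi\to\tau+\frac{\mu^2}\tau,\qquad \psi_\theta-\cot\theta\to0,\qquad\Gamma_\theta-\cot\theta\to0 .
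\end{equation}

\subsection{A destabilizing deformation}
Let $a,\omega,\chi$ be compactly supported functions of $(\xi,\theta)\in(0,\infty)\times(0,\pi)$. Let $h$ be the initial velocity of
\[
g_t=e^{-2\psi_t}\sigma_t+e^{2\psi_t}d\varphi^2,\qquad \sigma_t=e^{2\Gamma}\big[e^{2ta}d\xi^2+(d\theta+t\omega\,d\xi)^2\big],\qquad\psi_t=\psi+t\chi .
\]
The scalar curvature is $2e^{2\psi_t}(K_{\sigma_t}-|d\psi_t|^2_{\sigma_t})$, where $K$ is the Gauss curvature. Hence $R_{g_t}dV_{g_t}=-2e^{\psi_t}\mathcal G_t\,d\xi\,d\theta\,d\varphi$, where
\begin{align*}
\mathcal G_t&=\pa_\xi P_t-t\,\pa_\theta(\omega P_t)+\pa_\theta\big(e^{ta}(\Gamma_\theta+ta_\theta)\big)+e^{-ta}(\pa_\xi\psi_t-t\omega\,\pa_\theta\psi_t)^2+e^{ta}(\pa_\theta\psi_t)^2,\\
P_t&=e^{-ta}\big(\Gamma_\xi-t\omega_\theta-t\omega\Gamma_\theta\big)=\Gamma_\xi+tp-t^2\big(ap+\tfrac12a^2\Gamma_\xi\big)+O(t^3),
\end{align*}
and $p=-a\Gamma_\xi-\omega_\theta-\omega\Gamma_\theta$. Write $\mathcal G_t=t\mathcal G^{(1)}+t^2\mathcal G^{(2)}+O(t^3)$. The static vacuum equations say that $\iint\rho\,\mathcal G^{(1)}=0$ for all $\chi$, $a$, and $\omega$; that is,
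\begin{gather*}
(\rho\psi_\xi)_\xi+(\rho\psi_\theta)_\theta=0,\qquad \rho_{\theta\theta}+\rho_\xi\Gamma_\xi-\rho_\theta\Gamma_\theta=\rho(\psi_\xi^2-\psi_\theta^2),\\
-\rho_{\xi\theta}+\rho_\xi\Gamma_\theta+\rho_\theta\Gamma_\xi=2\rho\psi_\xi\psi_\theta .
\end{gather*}
Using these identities, we find
\begin{equation}\label{eq:div}
\rho\,\mathcal G^{(1)}=\pa_\xi\big[\rho p+2\rho\psi_\xi\chi\big]+\pa_\theta\big[(\rho_\xi-\rho\Gamma_\xi)\omega+\rho a_\theta+(\rho\Gamma_\theta-\rho_\theta)a+2\rho\psi_\theta\chi\big].
\end{equation}
If $\mathcal G^{(1)}=0$, then $R'(h)=0$ and $Q(h)=4\pi\iint\rho\,\mathcal G^{(2)}$. Integrate the first three terms of $\mathcal G_t$ by parts. The remaining multiples of $a^2$ cancel by the second identity above, and we obtain
\begin{equation}\label{eq:Qaxi}
\frac{Q(h)}{4\pi}=\iint\Big[\rho_\xi ap+\rho(\chi_\xi-\omega\psi_\theta-a\psi_\xi)^2+\rho_\theta\omega p+\rho\chi_\theta(\chi_\theta+2a\psi_\theta-2\omega\psi_\xi)\Big]d\xi\,d\theta .
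\end{equation}

The constraint $\mathcal G^{(1)}=0$ can be solved exactly, with no integration.

\begin{lemma}\label{le:param}
Let $\lambda=\psi_\theta/\psi_\xi$ and $c=\rho_\xi+\lambda\rho_\theta-\rho\lambda_\theta-(1+\lambda^2)\rho\Gamma_\xi$. Let $a_0$ and $\Psi$ be smooth and compactly supported in the region where $\psi_\xi\ne0$ and $c\ne0$. Define successively
\begin{gather*}
\omega=-c^{-1}\big[\Psi_\xi+\lambda\Psi_\theta+\rho\,\pa_\theta a_0+(\rho\Gamma_\theta-\rho_\theta+\lambda\rho\Gamma_\xi)a_0\big],\\
a=a_0-\lambda\omega,\qquad\chi=\frac{\Psi_\theta-\rho p}{2\rho\psi_\xi}.
\end{gather*}
Then $R'(h)=0$.
\end{lemma}
\begin{proof}
The first bracket in \eqref{eq:div} equals $\Psi_\theta$. In the second, substitute $2\rho\psi_\theta\chi=\lambda(\Psi_\theta-\rho p)$ and $a=a_0-\lambda\omega$. The terms in $\omega_\theta$ cancel, and the coefficient of $\omega$ is $c$. So the second bracket equals $-\Psi_\xi$.
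\end{proof}

The sign of $Q(h)$ will be decided by a one-dimensional integral.

\begin{lemma}\label{le:1d}
There are $\mathsf a,\mathsf f\in C_c^\infty(0,\infty)$ such that, with $\mathsf p=\mathsf f'-(\tau+\tau^{-1})\mathsf a$,
\[
I:=\int_0^\infty\Big[\mathsf a\mathsf p+\frac\tau4\big((\tau-\tau^{-1})\mathsf a-\tau\mathsf p'\big)^2\Big]d\tau<0 .
\]
\end{lemma}
\begin{proof}
We may choose $\mathsf a,\mathsf p\in C_c^\infty(0,\infty)$ freely, subject to $\int\big(\mathsf p+(\tau+\tau^{-1})\mathsf a\big)d\tau=0$. Fix $\mathsf p_0\in C_c^\infty(0,2)$ with $\mathsf p_0=-1$ near $\tau=1$ and $\int\mathsf p_0=0$. Put $C_0=\frac14\int\tau^3(\mathsf p_0')^2$. Let $\mathsf a\ge0$ be supported in $|\tau-1|<\eta$, with $\int\mathsf a=C_0+1$ and $\sup\mathsf a=O(\eta^{-1})$. Then $\int\tau(\tau-\tau^{-1})^2\mathsf a^2=O(\eta)$.

Take $\mathsf b\in C_c^\infty(1,2)$ with $\int\mathsf b=-\int(\tau+\tau^{-1})\mathsf a$, and for $T>1$ set $\mathsf p_1=(T\tau)^{-1}\mathsf b(T^{-1}\log\tau)$. This function is supported in $(2,\infty)$, and it satisfies $\int\mathsf p_1=\int\mathsf b$ and $\int\tau^3(\mathsf p_1')^2=O(T^{-1})$. So $\mathsf p=\mathsf p_0+\mathsf p_1$ is admissible, and $I=-1+O(\eta)+O(T^{-1})$. Choose $\eta$ small and then $T$ large.
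\end{proof}

\begin{proof}[Proof of Proposition~\ref{pr:unstable}]
Fix $\mathsf a,\mathsf f$ as in Lemma~\ref{le:1d}, supported in $(\tau_0,\tau_1)$ with $\tau_0>0$. We choose $\Lambda$ large, then $\epsilon$ small, and finally perturb the coordinate spheres.

\medskip\noindent{\bf Step 1: The deformation.} Fix a nonzero $\eta\in C_c^\infty(0,\pi)$ and a primitive $\vartheta$ of $\sin^2\theta$. Put
\[
a_0=\eta\cos(\Lambda\vartheta)\,\mathsf a(\tau),\qquad \hat\Psi=\mu\,\eta\sin\theta\,\sin(\Lambda\vartheta)\,\mathsf f(\tau),\qquad\Psi=\epsilon^2\hat\Psi .
\]
On a compact neighborhood of their supports, \eqref{eq:limits} shows that $\lambda$ converges and $c\to\sin\theta$ as $\epsilon\to0$. So Lemma~\ref{le:param} gives a tensor $h$ with $R'(h)=0$. With all derivatives in $(\tau,\theta)$, we have $a\to a_0$ and
\begin{align*}
\epsilon^{-1}\omega&\to\hat\omega=-\frac{\hat\Psi_\tau}{\sin\theta}-\tau\,\pa_\theta a_0,\\
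\epsilon^{-1}p&\to\hat p=-\Big(\tau+\frac{\mu^2}\tau\Big)a_0-\hat\omega_\theta-\hat\omega\cot\theta,\\
\epsilon^{-1}\chi&\to\hat\chi=\frac1{2\mu}\Big(\frac{\hat\Psi_\theta}{\sin\theta}-\tau\hat p\Big).
\end{align*}
The last two terms of \eqref{eq:Qaxi} contribute $O(\epsilon^3)$, so
\[
\frac{Q(h)}{4\pi\epsilon^2}\to J=\iint\Big[a_0\hat p+\tau\Big(\hat\chi_\tau-\frac{\mu a_0}\tau\Big)^2\Big]\sin\theta\,d\tau\,d\theta .
\]
Since $\Lambda\vartheta'=\mu$, as $\Lambda\to\infty$ we have
\begin{align*}
\hat p&=\mu^2\eta\cos(\Lambda\vartheta)\,\mathsf p+O(\Lambda),\\
\hat\chi_\tau-\frac{\mu a_0}\tau&=\frac\mu2\,\eta\cos(\Lambda\vartheta)\big((\tau-\tau^{-1})\mathsf a-\tau\mathsf p'\big)+O(1).
\end{align*}
Hence $J=\frac12\Lambda^2I\int_0^\pi\eta^2\sin^5\theta\,d\theta+O(\Lambda)$. Fix $\Lambda$ so large that $J<0$. Then $Q(h)<0$ for all small $\epsilon$.

\medskip\noindent{\bf Step 2: The coordinate spheres.} For $\xi\ge\epsilon\tau_0/2$ we have $1\le(x+1)Q_0\le C|\log\epsilon|$. So for small $\epsilon$, \eqref{eq:Gx} gives
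\[
\Gamma_x\ge\frac2{x+1}-2\delta Q_0-4\delta^2Q_0^2\ge\frac1{x+1},
\]
and $xH$ has a positive lower bound on this region. Now let $\tau\in[\tau_0,\tau_1]$. By \eqref{eq:weyl} and \eqref{eq:limits}, as $\epsilon\to0$, uniformly in $\tau$,
\[
\gamma\to4\gamma_{\bS^2}\quad\mbox{ and }\quad\epsilon^{-1}H\to\tfrac12\big(\tau+\Lambda^2\tau^{-1}\sin^4\theta\big)\qquad\mbox{ in }C^\infty(\bS^2).
\]
The principal curvatures $e^{\psi-\Gamma}\psi_\xi$ and $e^{\psi-\Gamma}(\Gamma_\xi-\psi_\xi)$ stay bounded, while $f\to0$ and $\nu(f)\to\frac14$. Fix $\epsilon$ small. Then the data lie in the interior of $\mathcal N$, and \eqref{eq:hyp} holds. Since $H$ is axisymmetric and even in $y$, the equator is a critical circle of $H$, and $H_{\theta\theta}<0$ there.

\medskip\noindent{\bf Step 3: Breaking the symmetry.} Put $s_i=\epsilon\tau_i$ and $u=\sin\theta\cos^2\theta\cos\varphi$, and let $\Si_s=\{\xi=s+\varsigma u\}$ for a small $\varsigma>0$. The lower bound on $xH$ persists, because near infinity these surfaces are asymptotic to dilations of one nearly round sphere. This gives (1). Property (3) and the first two assertions of (2) also persist.

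On the equator, $u$ and $du$ vanish. So the first variation of $H$ in $\varsigma$ is there a negative constant times $u_{\theta\theta}=2\cos\varphi$. Thus, along the ridge $\{H_\theta=0\}$ near the equator, $H=C_1-C_2\varsigma\cos\varphi+O(\varsigma^2)$ in $C^2$, with $C_2>0$. Its minimum along the ridge is a nondegenerate saddle of $H$. All of this is uniform in $s\in[s_0,s_1]$, which completes the proof.
\end{proof}

\begin{thebibliography}{99}
\bibitem{AAEH} S. Alexakis, Z. An, A. Ellithy, and L.-H. Huang, \emph{Existence of static vacuum extensions for Bartnik boundary data near Schwarzschild spheres}, arXiv:2411.02802.
\bibitem{AH22} Z. An and L.-H. Huang, \emph{Existence of static vacuum extensions with prescribed Bartnik boundary data}, Camb. J. Math. \textbf{10} (2022), 1--68.
\bibitem{AH24} Z. An and L.-H. Huang, \emph{Static vacuum extensions with prescribed Bartnik boundary data near a general static vacuum metric}, Ann. PDE \textbf{10} (2024); arXiv:2206.00079.
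\bibitem{AH26} Z. An and L.-H. Huang, \emph{Strict stability of the ADM mass and static vacuum extensions}, arXiv:2609.28101.
\bibitem{An15} M. T. Anderson, \emph{Local existence and uniqueness for exterior static vacuum Einstein metrics}, Proc. Amer. Math. Soc. \textbf{143} (2015), 3091--3096.
\bibitem{An23} M. T. Anderson, \emph{The Bartnik quasi-local mass conjectures}, arXiv:2308.01202.
\bibitem{AJ} M. T. Anderson and J. L. Jauregui, \emph{Embeddings, immersions and the Bartnik quasi-local mass conjectures}, Ann. Henri Poincar\'e \textbf{20} (2019), 1651--1698.
\bibitem{AK10} M. T. Anderson and M. A. Khuri, \emph{Uniqueness of static vacuum Einstein metrics and the Bartnik quasi-local mass}, arXiv:1003.2803.
\bibitem{AK13} M. T. Anderson and M. A. Khuri, \emph{On the Bartnik extension problem for the static vacuum Einstein equations}, Classical Quantum Gravity \textbf{30} (2013), 125005.
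\bibitem{Ba89} R. Bartnik, \emph{New definition of quasilocal mass}, Phys. Rev. Lett. \textbf{62} (1989), 2346--2348.
\bibitem{Ba93} R. Bartnik, \emph{Quasi-spherical metrics and prescribed scalar curvature}, J. Differential Geom. \textbf{37} (1993), 31--71.
\bibitem{Ba02} R. Bartnik, \emph{Mass and $3$-metrics of non-negative scalar curvature}, Proceedings of the ICM (Beijing, 2002), Vol. II, 231--240.
\bibitem{Be} A. L. Besse, \emph{Einstein manifolds}, Springer, 1987.
\bibitem{Co} J. Corvino, \emph{Scalar curvature deformation and a gluing construction for the Einstein constraint equations}, Comm. Math. Phys. \textbf{214} (2000), 137--189.
\bibitem{El} A. Ellithy, \emph{Local well-posedness of the Bartnik static extension problem near Schwarzschild spheres}, arXiv:2411.02801.
\bibitem{ER} G. Erez and N. Rosen, \emph{The gravitational field of a particle possessing a multipole moment}, Bull. Res. Council Israel \textbf{8F} (1959), 47--50.
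\bibitem{IK} A. Ishibashi and H. Kodama, \emph{Stability of higher-dimensional Schwarzschild black holes}, Prog. Theor. Phys. \textbf{110} (2003), 901--919.
\bibitem{LM} S. Lu and P. Miao, \emph{Variation and rigidity of quasi-local mass}, arXiv:1802.10070.
\bibitem{Mi} P. Miao, \emph{On existence of static metric extensions in general relativity}, Comm. Math. Phys. \textbf{241} (2003), 27--46.
\bibitem{Mo} V. Moncrief, \emph{Gravitational perturbations of spherically symmetric systems. I}, Ann. Physics \textbf{88} (1974), 323--342.
\bibitem{ML} M. Morse and S. B. Littauer, \emph{A characterization of fields in the calculus of variations}, Proc. Nat. Acad. Sci. U.S.A. \textbf{18} (1932), 724--730.
\bibitem{Wa} F. W. Warner, \emph{The conjugate locus of a Riemannian manifold}, Amer. J. Math. \textbf{87} (1965), 575--604.
\bibitem{We} H. Weyl, \emph{Zur Gravitationstheorie}, Ann. Physik \textbf{54} (1917), 117--145.
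\end{thebibliography}
\end{document}
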